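\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\epsilon}
\newcommand{\trans}{\rightsquigarrow}

\title[The Pan--Rong conjecture above dimension five]{Fundamental Groups in the Pan--Rong Conjecture above Dimension Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

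\begin{document}

\begin{abstract}
For every $n\ge6$ and every subgroup $\Gamma$ of $\Q$, we construct an open $n$-manifold with nonnegative Ricci curvature and fundamental group $\Gamma$ whose universal cover has Euclidean volume growth. Thus the finite generation conjecture of Pan and Rong, which is known up to dimension five, is false in all remaining dimensions. We also prove that, under the same curvature and volume assumptions and in every dimension, the fundamental group has an abelian subgroup whose index is bounded in terms of the dimension and the volume growth constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By an open manifold we mean a connected, complete, noncompact one. For an open $n$-manifold with $\Ric\ge0$, \emph{Euclidean volume growth} means that the Bishop--Gromov ratio stays bounded below:
\begin{equation}\label{eq:v}
\frac{\vol B_r(p)}{\omega_nr^n}\ge\theta>0\qquad\text{for all }r>0.
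\end{equation}
Milnor's conjecture, that $\Ric\ge0$ makes $\pi_1$ finitely generated, is true for $n\le3$ \cite{CV35,Liu13} and false for $n\ge4$ \cite{BNS25a,BNS25b,WY26}. Pan and Rong \cite{PR18} conjectured that it becomes true if the universal cover satisfies \eqref{eq:v}. Huang and Huang \cite{HH25} proved this for $n=4$. Huang \cite[Theorem 1.1]{Hua26} proved it for $n=5$, and showed that the group is then virtually abelian. We determine what happens to each of these two conclusions in the remaining dimensions. The first one fails in all of them.

\begin{thm}\label{thm:main}
Let $n\ge6$ and let $\Gamma$ be a subgroup of $\Q$. There is an open $n$-manifold $M$ with $\Ric\ge0$ and $\pi_1(M)\cong\Gamma$ whose universal cover has Euclidean volume growth.
\end{thm}

Together with the results above, this shows that the Pan--Rong conjecture holds in dimension $n$ if and only if $n\le5$. The examples come from the following five dimensional ones, in which the action is allowed to have fixed points.

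\begin{thm}\label{thm:five}
Every subgroup $A$ of $\Q/\Z$ acts isometrically and properly discontinuously on some simply connected open $5$-manifold $X$ with $\Ric>0$ and Euclidean volume growth.
\end{thm}

The second conclusion survives in every dimension.

\begin{thm}\label{thm:abelian}
Let $M$ be an open $n$-manifold with $\Ric\ge0$ whose universal cover satisfies \eqref{eq:v}. Then $\pi_1(M)$ has an abelian subgroup of index at most $C(n,\theta)$.
\end{thm}

Theorem \ref{thm:abelian} was known when the escape rate is not $1/2$ \cite{Pan24}, under stability assumptions at infinity \cite{Pan25}, and when all asymptotic cones of $M$ split off $\R^{n-6}$ \cite[Theorem 1.3]{Hua26}.

\begin{rem}
The examples of Theorem \ref{thm:main} are products with $\R^{n-6}$. So the splitting of $\R^{n-5}$ assumed in \cite[Theorem 1.2]{Hua26} cannot be weakened to a splitting of $\R^{n-6}$. By \cite[Theorem 0.5]{PR18}, they also disprove the scaling nonvanishing conjecture \cite[Conjecture 0.7]{PR18} for $n\ge6$.
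\end{rem}

\subsection*{Outline of the proof}

We follow the inductive scheme of Bru\`e, Naber and Semola \cite{BNS25a}, and use equivariant cobordisms as Wu and Yan do \cite{WY26}. A compact piece carrying an action of a finite cyclic group is copied several times. The copies are attached to a branching piece, on which a larger cyclic group permutes them. The action on the new boundary must then be untwisted before the step can be repeated. The difficulty is that \eqref{eq:v} allows only a summable loss of volume ratio in the whole process.

Our boundaries are $4$-spheres with linear actions of $T^2$. We untwist by repeating a single move, which replaces the weights $(\alpha,\beta)$ by $(\alpha,\beta-\alpha)$. Since it is always the same move up to an automorphism of $T^2$, it is available at a fixed positive volume ratio, however often it is used. The move changes the topology of the cross-section:
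$$S^4\longrightarrow\CP^2\#\overline{\CP}{}^2\longrightarrow S^4 .$$
The middle manifold has four fixed points. Two of them have weights $(\alpha,\beta)$ and two have weights $(\alpha,\beta-\alpha)$, up to sign. The first arrow creates the second pair, and the second arrow cancels the first pair. Both arrows come from a gluing result, Proposition \ref{prop:caps}, in which the loss of volume is arbitrarily small. It builds on Perelman's gluing lemma \cite{Per97} and the slowly varying cones of Colding and Naber \cite{CN13}. Earlier noncollapsed examples with infinite topology or with varying cross-sections are in \cite{Men00,CN13,Rei24}.

For Theorem \ref{thm:abelian}, we count how many powers of an isometry are needed to move some point of $B_r(p)$ by $\eps r$. The cone structure at infinity and the absence of small subgroups show that this number is $o(r^2)$ along a geometric sequence of radii. For a suitable central element of a Heisenberg group it would exceed $r^2$.

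\subsection*{AI disclosure}
The arguments and the text of this paper were produced by an AI system.

\section{Preliminaries}

\subsection{Conventions and basic lemmas}

In this section and the next, $K$ is a compact Lie group acting on all manifolds considered. Metrics, functions and identifications are $K$-invariant unless we say otherwise. Closed manifolds are connected and have dimension $m\ge3$. The second fundamental form $\II$ of a boundary is taken with the sign for which Euclidean balls have $\II>0$.

\begin{lem}[{\cite[Section 4]{Per97}, \cite[Theorem 2]{BWW19}}]\label{lem:perelman}
Glue two manifolds with $\Ric>0$ by an isometry of compact boundary components along which $\II_1+\II_2>0$. The resulting metric can be smoothed to one with $\Ric>0$ by a change that is arbitrarily small in $C^0$ and supported arbitrarily near the seam.
\end{lem}

The smoothing is carried out in the normal coordinate only, so it preserves symmetries; see also \cite[Lemma 3.2]{WY26}.

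We pass from $\Ric\ge0$ to $\Ric>0$ by conformal changes, as in \cite{Ehr76}. On a compact $d$-manifold with $\Ric\ge0$, put $\mathcal Lu=(d-2)\nabla^2u+(\Delta u)g$. Then
$$\Ric(e^{2\tau u}g)=\Ric(g)-\tau\mathcal Lu+O(\tau^2).$$
Call $u$ \emph{admissible} if $\mathcal Lu(\xi,\xi)<0$ for all unit $\xi$ with $\Ric(\xi,\xi)=0$. In that case $e^{2\tau u}g$ has $\Ric>0$ for all small $\tau>0$. Call $g$ \emph{quasi-positive} if $\Ric\ge0$ everywhere and $\Ric>0$ at some point.

\begin{lem}\label{lem:conformal}
\begin{enumerate}
\item A quasi-positive metric on a closed manifold has an admissible function. If two metrics with $\Ric>0$ are joined by a path of quasi-positive metrics, they are joined by a path of metrics with $\Ric>0$.
\item Let $Q$ be compact and connected with $\Ric\ge0$. Let $\partial'Q$ be an invariant union of boundary components, and $t$ the distance to it. If the metric is quasi-positive, or if $\partial'Q\ne\partial Q$, there is an admissible function equal to $-e^{\Lambda t}$ near $\partial'Q$, for some $\Lambda>0$.
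\end{enumerate}
\end{lem}

\begin{proof}
Take a function $\varphi$, not necessarily invariant, with finitely many critical points; in (2) let $\varphi=t$ near $\partial'Q$. By an isotopy fixed near $\partial'Q$, move the critical points into the set where $\Ric>0$, or out of $Q$ through another boundary component. We have
$$\mathcal L(-e^{\Lambda\varphi})=-\Lambda e^{\Lambda\varphi}\bigl(\Lambda(d-2)\,d\varphi^2+\Lambda|d\varphi|^2g+\mathcal L\varphi\bigr).$$
So $-e^{\Lambda\varphi}$ satisfies the required inequality for large $\Lambda$, and so does its average over $K$.

Along a path $g_s$ of quasi-positive metrics, admissibility is open in $s$ and convex in $u$. A partition of unity gives admissible functions $u_s$, which we may take to be zero at the two ends. Then $e^{2\tau u_s}g_s$ has $\Ric>0$ for one small $\tau$ and all $s$.
\end{proof}

A \emph{class} is a closed manifold with a quasi-positive metric, up to equivariant diffeomorphisms and paths of quasi-positive metrics. Every class has \emph{representatives} with $\Ric>0$, and any two are joined through such metrics.

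\subsection{Levels and transitions}

For a metric $g$ with $\Ric>0$ on a closed $m$-manifold, put
$$\nu(g)=\Bigl(\frac{\min\Ric}{m-1}\Bigr)^{m/2}\vol(g).$$
This is continuous and scale invariant. The multiple of $g$ with volume $v$ has $\Ric>m-1$ exactly when $v<\nu(g)$.

\begin{defn}
Consider a boundary component of an $(m+1)$-manifold, with induced metric $\bar g$. It has \emph{type} $g$ if $\bar g$ is isometric to a constant multiple of $g$. It is \emph{outgoing}, respectively \emph{incoming}, \emph{at level} $v$ if
$$\II>(v/\vol\,\bar g)^{1/m}\bar g,\qquad\text{respectively}\qquad\II>-(v/\vol\,\bar g)^{1/m}\bar g .$$
\end{defn}

These conditions are open and scale invariant. In an annulus of the cone over $g$, the inner boundary is incoming at all levels above $\vol(g)$, and the outer boundary is outgoing at all levels below $\vol(g)$. By Lemma \ref{lem:perelman}, an outgoing and an incoming component of the same type and level can be glued after rescaling.

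The next lemma is a form of the construction in \cite{CN13}.

\begin{lem}\label{lem:cylinder}
Let $0<v_-<v_+$, and let $g_s$, $s\in[0,1]$, be a path of metrics on $N$ with $\Ric>0$ and $\nu(g_s)>v_-$. There is a cylinder with $\Ric>0$ that has an incoming boundary of type $g_0$ and level $v_+$, and an outgoing boundary of type $g_1$ and level $v_-$. For all large $L$ one can take
\begin{equation}\label{eq:cyl}
\bigl([1,e^L]\times N,\ dr^2+r^2\hat g_{(\log r)/L}\bigr),
\end{equation}
where $\hat g_s$ is a fixed path of metrics with volumes in $(v_-,v_+)$.
\end{lem}

\begin{proof}
We may assume that the path is smooth. Rescale $g_s$ so that its volume has negative derivative and stays between $v_-$ and $\min\{v_+,\min_s\nu(g_s)\}$. Apply Moser's argument, using gradient vector fields so that it is equivariant. This gives isometric metrics $\hat g_s$ whose volume forms are constant multiples of one another. Thus $\Ric(\hat g_s)>m-1$, and $B=\frac12\hat g_s^{-1}\partial_s\hat g_s$ has $\tr B<0$.

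The slices of \eqref{eq:cyl} have shape operator $r^{-1}(I+B/L)$. For a unit vector $\xi$ tangent to a slice, the Riccati, Codazzi and Gauss equations give
$$r^2\Ric(\partial_r,\partial_r)=-\frac{\tr B}{L}+O(L^{-2}),\qquad r^2\Ric(\partial_r,\xi)=O(L^{-1}),$$
$$r^2\Ric(\xi,\xi)\ge\min\Ric(\hat g_s)-(m-1)+O(L^{-1}).$$
Hence $\Ric>0$ for large $L$. The boundary conditions follow from the formula for the shape operator.
\end{proof}

\begin{defn}
Let $\cN_1,\dots,\cN_k,\cN$ be classes, $k\ge0$, with representatives $g_1,\dots,g_k,g$. We write $\cN_1+\dots+\cN_k\trans\cN$ if there is a \emph{threshold} $v_*>0$ with the following property. For all $0<v_-<v_+<v_*$ there is a compact connected manifold with $\Ric>0$ whose boundary consists of incoming components of types $g_1,\dots,g_k$ and level $v_+$, and one outgoing component of type $g$ and level $v_-$. For $k=0$ we write $\emptyset\trans\cN$.
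\end{defn}

By Lemma \ref{lem:cylinder}, only the threshold depends on the representatives. Gluing at intermediate levels shows that $\trans$ is transitive. It also shows that $\emptyset\trans\cN_2$ and $\cN_1+\cN_2\trans\cN$ imply $\cN_1\trans\cN$.

\section{Gluing three caps}

Let $(Z,g_Z)$ be a closed connected $(m-1)$-manifold with $\Ric>0$. A \emph{cap} over $Z$ is a compact connected quasi-positive $m$-manifold with boundary $(Z,g_Z)$ whose metric is a product near the boundary. Two caps determine a class $W_1\cup W_2$.

\begin{prop}\label{prop:caps}
For any three caps $W_1,W_2,W_3$ over $Z$,
$$(W_1\cup W_2)+(W_2\cup W_3)\trans W_1\cup W_3 .$$
\end{prop}

We deform the two incoming metrics until their cones are close to $\R\times C(Z)$. Then we cut each cone along a convex hypersurface across its $W_2$-end, and glue the two cuts together.

\begin{proof}
\textbf{Step 1: necks.} Let $t$ be the distance to $\partial W_i$. On the product collar, every function of $t$ with negative second derivative is admissible. So the function given by Lemma \ref{lem:conformal}(2) can be changed on the collar, and shifted by a constant, to equal $-t^2$ near the boundary. Make the corresponding conformal change on all three caps, with the same small $\tau$. The classes $W_i\cup W_j$ do not change, and now $\Ric>0$. In the coordinate $\phi=e^{-\tau t^2}$, the metric near the boundary is
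\begin{equation}\label{eq:neck}
\frac{d\phi^2}{p(\phi)}+\phi^2g_Z
\end{equation}
with $p=p_0:=-4\tau\log\phi$. Fix $\phi_0<\phi_1<1$ such that this description holds for $\phi\ge\phi_0$ and $\Ric_Z\ge2(m-2)p_0(\phi_0)$.

A \emph{profile} is a smooth function $p$ on $[\phi_0,\infty)$ that equals $p_0$ near $\phi_0$, satisfies $p'<0$, and has a zero $\phi_p$. Let $g_{ij}^p$ be the metric on $W_i\cup W_j$ obtained by replacing the two collars $\{\phi\ge\phi_0\}$ with the double of \eqref{eq:neck} on $[\phi_0,\phi_p]\times Z$. It is smooth, because the zero is simple. On the neck there are no mixed Ricci terms, and the Ricci curvatures normal and tangent to $Z$ are
$$-\frac{(m-1)p'}{2\phi},\qquad-\frac{p'}{2\phi}+\frac{\Ric_Z-(m-2)p}{\phi^2}.$$
Both are positive. The profiles form a convex set containing $p_0$, so every $g_{ij}^p$ represents $W_i\cup W_j$.

Call $p$ a \emph{$\kappa$-profile} if $p'\le-2\kappa^2\phi$. Then $p+\kappa^2\phi^2\le p_0(\phi_0)+\kappa^2$. It follows that there is $\kappa_0>0$ such that, for $\kappa\le\kappa_0$ and all $\kappa$-profiles $p$,
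\begin{equation}\label{eq:nu}
\Ric(\kappa^2g_{ij}^p)\ge m-1,\qquad\text{and hence}\qquad\nu(g_{ij}^p)\ge\vol(\kappa^2g_{ij}^p).
\end{equation}

\textbf{Step 2: choice of the cross-sections.} Let $\eta$ be a nonincreasing cutoff, equal to $1$ near $\phi_0$ and to $0$ for $\phi\ge\phi_1$. For $0<b\le b_0:=p_0(\phi_1)^{1/2}$ put
$$p_{b,\kappa}=\eta p_0+(1-\eta)(b^2-\kappa^2\phi^2),\qquad g_{ij}^{b,\kappa}=\kappa^2g_{ij}^{p_{b,\kappa}}.$$
Since $\eta'(p_0-b^2+\kappa^2\phi^2)\le0$, this is a $\kappa$-profile once $\kappa_0^2\le2\tau$. Suppose $\kappa\phi_1<b$ and substitute $\kappa\phi=b\sin t$. Then $g_{ij}^{b,\kappa}$ consists of the two pieces $\hat W_i,\hat W_j$ cut off at $\phi=\phi_1$, joined by
$$dt^2+\sin^2t\;g_b,\qquad\eps\le t\le\pi-\eps,$$
where $g_b=b^2g_Z$ and $\sin\eps=\kappa\phi_1/b$. Note that $\Ric(g_b)\ge m-2$. As $\kappa\to0$, locally uniformly in $b$,
$$\vol(g_{ij}^{b,\kappa})\longrightarrow V(b):=b^{m-1}\vol(Z)\int_0^\pi\sin^{m-1}t\,dt .$$
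Put $v_*=V(b_0)/2$. Decrease $\kappa_0$ so that $\kappa_0\phi_1<b_0$ and $\vol(g_{ij}^{b_0,\kappa})\ge v_*$ for $\kappa\le\kappa_0$. We use $g_{ij}:=g_{ij}^{b_0,\kappa_0}$ as representatives.

Let $0<v_-<v_+<v_*$, and choose $b_1<b_0$ with $v_-<V(b_1)<v_+$. For small $\kappa$, let $b$ minimize $\vol(g_{ij}^{b,\kappa})$ over $[b_1,b_0]$. The same $b$ works for all pairs $ij$, because these volumes differ by terms independent of $b$. If $\kappa$ is small enough, then $\eps$ is as small as we wish, and the following hold.
\begin{itemize}
\item[(a)] $\vol(g_{ij}^{b,\kappa})<v_+$, and $g_{ij}$ is joined to $g_{ij}^{b,\kappa}$ through metrics with $\nu\ge\vol(g_{ij}^{b,\kappa})$.
\item[(b)] $2b^{m-1}\vol(Z)\int_\eps^{\pi/2-3\eps}\sin^{m-1}t\,dt>v_-$.
\end{itemize}
For the path in (a), first decrease $\kappa_0$ to $\kappa$, then decrease $b_0$ to $b$, and use \eqref{eq:nu}.

\textbf{Step 3: cutting and gluing the cones.} For $i=1,3$ let $C_i$ be the cone over $g_{2i}^{b,\kappa}$, with radial function $r$ and with $\hat W_2$ attached at $t=\eps$. It has $\Ric\ge0$. In the coordinates $(x,y)=(r\cos t,r\sin t)$, its middle part is the product of the plane sector $\eps\le t\le\pi-\eps$ with $Z$, with metric $dx^2+dy^2+y^2g_b$.

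Choose a smooth function $\vartheta(l)$, $l\ge0$, with $0\le\vartheta'\le1$, equal to $\eps+l$ near $0$ and to $2\eps$ for $l\ge2\eps$. Let $c(l)=(x(l),y(l))$ be the curve with
$$c(0)=(\cos\eps,\sin\eps),\qquad c'=(-\sin\vartheta,\cos\vartheta).$$
It is convex; it first follows the unit circle and then becomes a straight line. Thus $H=(\{1\}\times\hat W_2)\cup(c\times Z)$ is a smooth hypersurface in $C_i$. Let $D_i$ be the side of $H$ containing the vertex. For small $\eps$, $H$ has a normal collar of width $1/2$ in $D_i$ that misses $\{r\le1/3\}$. The metric on it is $ds^2+g_s$, $-1/2\le s\le0$, where
$$g_s=\begin{cases}(1+s)^2g_{\hat W_2}&\text{on }\hat W_2,\\(1+s\vartheta')^2dl^2+(y(l)+s\sin\vartheta)^2g_b&\text{on }c\times Z.\end{cases}$$
This is the same for $i=1$ and $i=3$. Glue $D_1$ to $D_3$ along $H$; the metric on the union of the collars is $ds^2+g_{-|s|}$. Choose a smooth even concave function $\psi$ with $\psi''(0)<0$ and $\psi(s)=-|s|$ for $|s|\ge1/4$. Replace the metric on the collars by the smooth metric $ds^2+g_{\psi(s)}$.

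We check that $\Ric\ge0$. Over $\hat W_2$ this follows from $\psi''\le0$, $|\psi'|\le1$ and $\Ric_{\hat W_2}\ge m-1$. Over $c\times Z$ the metric is a warped product $g_\Sigma+\rho^2g_b$ over a surface $\Sigma$. Its Ricci tensor has the two blocks
$$K_\Sigma\, g_\Sigma-(m-1)\frac{\nabla^2\rho}{\rho},\qquad\frac{\Ric(g_b)-(m-2)|\nabla\rho|^2}{\rho^2}-\frac{\Delta\rho}{\rho},$$
so it suffices to have
\begin{equation}\label{eq:warp}
K_\Sigma\ge0,\qquad\nabla^2\rho\le0,\qquad|\nabla\rho|\le1.
\end{equation}
Here $g_\Sigma=ds^2+J^2dl^2$ with $J=1+\psi\vartheta'$, and $\rho=y(l)+\psi\sin\vartheta$. Thus $K_\Sigma=-\psi''\vartheta'/J\ge0$. In the orthonormal frame $\partial_s,J^{-1}\partial_l$,
$$\nabla\rho=(\psi'\sin\vartheta,\ \cos\vartheta),\qquad\nabla^2\rho=\mathrm{diag}\Bigl(\psi''\sin\vartheta,\ -\frac{(1-\psi'^2)\vartheta'\sin\vartheta}{J}\Bigr).$$
This proves \eqref{eq:warp}.

\textbf{Step 4: the outer end.} For $l\ge1$, the functions $(s,l)$ extend to Euclidean coordinates on the union of the two plane regions. This union is bounded by two rays, each making the angle $\pi/2-3\eps$ with the $l$-axis. On it $\rho=y(l)+\psi(s)\sin2\eps$, and $y'=\cos2\eps$. Choose a smooth convex function $\lambda(l)$ that equals $1$ for $l\le2$ and $\eps l$ for large $l$. For $l\ge1$, replace $\rho$ by
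$$\rho=y(l)+\lambda(l)\,\psi\bigl(s/\lambda(l)\bigr)\sin2\eps .$$
This changes $\rho$ only where $|s|\le\lambda/4$. The function $\lambda\psi(s/\lambda)$ is concave in $(s,\lambda)$, and its $\lambda$-derivative lies in $[-1/4,0]$. Hence the new $\rho$ is positive and concave, with $0\le\rho_l\le\cos2\eps$ and $|\rho_s|\le\sin2\eps$. So \eqref{eq:warp} still holds.

Under blow-down the two vertices merge. Away from them, our space converges smoothly to the cone over a metric $g'$ on $W_1\cup W_3$. This metric consists of $\hat W_1$ and $\hat W_3$ joined by
$$dt^2+\varrho(t)^2g_b,\qquad\eps\le t\le\pi-5\eps .$$
Here $\varrho$ is symmetric about the midpoint and equals $\sin t$ for $t\le\pi/2-3\eps$. The limit of $\rho$ is concave and homogeneous, so $\varrho''+\varrho\le0$, with strict inequality at the midpoint. Put $\kappa\phi=b\varrho$ and $p=b^2\varrho'^2$. Then $p$ extends to a $\kappa$-profile with $g'=\kappa^2g_{13}^p$, and $p=p_{b,\kappa}$ for $\kappa\phi\le b\cos3\eps$. Interpolate linearly between $p$ and $p_{b,\kappa}$. By \eqref{eq:nu}, (b) and (a), we obtain:
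\begin{itemize}
\item[(c)] $\vol(g')>v_-$, and $g'$ is joined to $g_{13}$ through metrics with $\nu>v_-$.
\end{itemize}

\textbf{Step 5: the boundary.} Far out, let $\hat r$ equal $\sqrt{s^2+l^2}$ on the sector $|s|\le l/2$, and equal the radial function of $C_1$ or $C_3$ outside the sector $|s|\le l$. Interpolate by a cutoff in $s/l$. Let $Q$ be the compact region between the two spheres $\{r=1/4\}$ and the hypersurface $\{\hat r=R\}$. Fix a level $v''$ between $v_-$ and $\vol(g')$. By Step 4, for large $R$ the outer boundary is outgoing at level $v''$, and its type is arbitrarily close to $g'$.

Apply Lemma \ref{lem:conformal}(2), with $\partial'Q$ the two inner spheres, and pass to $e^{2\tau'u}$ times the metric for small $\tau'>0$. Then $\Ric>0$, and the statement about the outer boundary remains true. Near the inner spheres $u$ is a function of $r$ with $u'<0$. So these spheres keep their types $g_{2i}^{b,\kappa}$, and their scale invariant principal curvatures are multiplied by $1+\tau'u'/4<1$. Each is therefore incoming at some level \emph{strictly below} $\vol(g_{2i}^{b,\kappa})$.

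By (a) and Lemma \ref{lem:cylinder}, we can attach cylinders to the inner spheres to get incoming boundaries of types $g_{12},g_{23}$ and level $v_+$. By (c), the continuity of $\nu$, and the same lemma, we can attach a cylinder to the outer boundary to get an outgoing boundary of type $g_{13}$ and level $v_-$.
\end{proof}

\section{Failure of finite generation}

Let $T=(\R/\Z)^2$. For a character $\alpha\colon T\to\R/\Z$, let $\C_\alpha$ be $\C$ with the action by $e^{2\pi i\alpha}$. For a basis $(\alpha,\beta)$ of the character lattice, let $S(\alpha,\beta)$ be the round unit sphere in $\C_\alpha\oplus\C_\beta\oplus\R$. We first derive Theorems \ref{thm:five} and \ref{thm:main} from two propositions, which are proved afterwards.

\begin{prop}[Branching]\label{prop:branch}
Let $k\ge1$, $K_k=\ker(k\beta)\subset T$, and $0<v_-<v_+<\vol(S^4)$. There is a compact connected $5$-dimensional $K_k$-manifold with $\Ric>0$ whose boundary consists of
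\begin{enumerate}
\item one outgoing component of type $S(\alpha,\beta)$ and level $v_-$;
\item $k$ incoming components of level $v_+$, permuted simply transitively by $K_k/\ker\beta$, each of type $S(\alpha,\beta)$ as a $\ker\beta$-manifold.
\end{enumerate}
\end{prop}

\begin{prop}[Shear]\label{prop:shear}
As classes of $T$-manifolds, $S(\alpha,\beta)\trans S(\alpha,\beta-\alpha)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:five}]
Let $v_*<\vol(S^4)$ be a threshold in Proposition \ref{prop:shear} for the round representatives. Any two bases differ by an automorphism of $T$, so $v_*$ works for all of them. Fix levels $v_*>v_0>v_1>\cdots$ with limit $v_\infty>0$.

Write $A=\bigcup_jA_j$ with $A_j=\frac1{n_j}\Z/\Z$, $n_0=1$ and $n_{j+1}=k_jn_j$. Call the action of $A_j$ on $S^4\subset\C\oplus\C\oplus\R$ \emph{standard} if $a$ multiplies the first coordinate by $e^{2\pi ia}$ and fixes the others. We construct compact connected $A_j$-manifolds $\Omega_j$, each made of pieces with $\Ric>0$ glued along seams as in Lemma \ref{lem:perelman}. The boundary of $\Omega_j$ will be a round $S^4$ with the standard action, outgoing at level $v_j$. For $\Omega_0$ take a small ball in the round $S^5$, with center $p$.

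Suppose $\Omega_j$ is given. Embed $A_{j+1}$ in $T$ by
$$\alpha(a)=a,\qquad\beta(a)=n_ja .$$
Then $A_{j+1}\subset K_{k_j}$ and $A_{j+1}\cap\ker\beta=A_j$. So $A_{j+1}\times_{A_j}\Omega_j$, which consists of $k_j$ copies of $\Omega_j$, can be glued $A_{j+1}$-equivariantly to the incoming boundary of a manifold from Proposition \ref{prop:branch}. The new boundary has type $S(\alpha,\beta)$. Attach $n_j$ manifolds from Proposition \ref{prop:shear} one after another, to reach the type $S(\alpha,\beta-n_j\alpha)$. Since $\beta-n_j\alpha$ vanishes on $A_{j+1}$, the action on the boundary is standard again. Finally attach a cylinder \eqref{eq:cyl} for the constant round path, and call the result $\Omega_{j+1}$. These $n_j+2$ operations use successive levels of any subdivision of $[v_{j+1},v_j]$.

The last cylinder is rescaled by a factor $\rho_j$ that does not depend on $L$. Choose $L\ge1$ so that its length is at least $1$, and so that $R_j=\rho_je^L$ exceeds both $j$ and the diameter of the part built before it. Then
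\begin{equation}\label{eq:growth}
\Omega_{j+1}\subset B_{2R_j}(p),\qquad\vol(\Omega_{j+1})\ge\tfrac1{10}v_\infty R_j^5 .
\end{equation}

Regard $\Omega_j$ as the identity copy in $\Omega_{j+1}$, and put $X=\bigcup_j\Omega_j$. The actions fit together to an isometric action of $A$. If $a\in A_{i+1}\setminus A_i$ and $i\ge j$, then $a\Omega_j\cap\Omega_j\subset a\Omega_i\cap\Omega_i=\emptyset$. So the action is properly discontinuous.

The seams form a locally finite invariant family. Smooth them equivariantly by Lemma \ref{lem:perelman}, changing the metric by a factor of at most $2$. Then $X$ has $\Ric>0$. It is complete, because a divergent curve crosses infinitely many of the long cylinders. By \eqref{eq:growth} and Bishop--Gromov comparison, it has Euclidean volume growth.

For a compact connected manifold $\Omega$ with $\Ric>0$ and convex boundary, the map $\pi_1(\partial\Omega)\to\pi_1(\Omega)$ is onto \cite{Law70}. Apply this to $\Omega_j$ with its interior seams smoothed. Since $\partial\Omega_j=S^4$, every $\Omega_j$ is simply connected, and hence so is $X$.
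\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For trivial $\Gamma$ take $\R^n$. Otherwise we may assume $\Z\subset\Gamma\subset\Q$. Let $X$ be given by Theorem \ref{thm:five} for $A=\Gamma/\Z$, and let $\Gamma$ act on $\R\times X$ by
$$q\cdot(t,x)=(t+q,[q]x).$$
This action is isometric and free. If $q$ moves a compact set $[-R,R]\times E$ so that it meets itself, then $|q|\le2R$ and $[q]$ lies in a finite subset of $A$. Only finitely many $q$ do this, so the action is properly discontinuous. Take $M=((\R\times X)/\Gamma)\times\R^{n-6}$. It is noncompact because $X/A$ is: the image of $\partial\Omega_j$ goes to infinity. Its universal cover is $\R^{n-5}\times X$.
\end{proof}

\subsection{The branching piece}

\begin{proof}[Proof of Proposition \ref{prop:branch}]
We use graphs of convex functions on $\R^5=\C_\alpha\oplus\C_\beta\oplus\R$. For $y\in\R^5$, let $z$ be its component in $\C_\alpha\oplus\R$. If $f$ is convex and positively homogeneous of degree one, its graph is a cone. Let $\cV(f)$ be the volume of the link of this cone. It is continuous under locally uniform convergence of convex functions, and $\cV(a|z|)=\vol(S^4)/(1+a^2)$. Fix $a>0$ such that this number lies in $(v_-,v_+)$.

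Let $q_1,\dots,q_k$ be the $k$-th roots of unity in $\C_\beta$. Choose a positive smooth $K_k$-invariant function $d$ on $\R^5\setminus\{q_1,\dots,q_k\}$, equal to $|y-q_i|$ near $q_i$ and to $|y|$ for large $|y|$. Put
$$F(y)=a\sqrt{|z|^2+\delta^2d(y)^2}+\eps\sqrt{1+|y|^2}.$$
The function $\sqrt{|z|^2+w^2}$ is convex in $(z,w)$, with $w$-derivative in $[0,1]$ for $w>0$. So the Hessian of the first term is nonnegative wherever $\nabla^2d\ge0$, and is at least $-a\delta|\nabla^2d|$ elsewhere. The second case occurs only in a compact set that avoids the $q_i$. Hence $\nabla^2F>0$ away from the $q_i$ when $\delta\ll\eps$, and the graph of $F$ has positive sectional curvature there.

The blow-up of $F$ at $q_i$ and its blow-down converge, smoothly away from the origin, to
$$f_i=a\sqrt{|z|^2+\delta^2|y|^2}+\frac{\eps\langle q_i,y\rangle}{\sqrt2},\qquad f_\infty=a\sqrt{|z|^2+\delta^2|y|^2}+\eps|y|.$$
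For $f\in\{f_1,f_\infty\}$ and $s>0$, the link of $sf$ has $\sec>1$ by the Gauss equation, so its $\nu$ exceeds $\cV(sf)$. For $s=0$ the link is the round sphere. Take $\eps$ so small that $\cV(f_1)<v_+$ and $\cV(sf_\infty)>v_-$ for all $s\in[0,1]$. Let $s_0$ minimize $\cV(sf_1)$ on $[0,1]$. Then $s_0>0$, since $\cV(0)>v_+$. We can choose $v'$ with $\cV(s_0f_1)<v'<v_+$ such that the links of $sf_1$, $0\le s\le s_0$, all have $\nu>v'$.

Intersect the graph of $s_0F$ with a large ball about the origin of $\R^6$, and remove small balls of equal radius about its $k$ vertices. The inner boundary at $q_1$ is incoming at level $v'$, and its type is close to the link of $s_0f_1$. The outer boundary is outgoing at a level above $v_-$, and its type is close to the link of $s_0f_\infty$. Apply Lemma \ref{lem:cylinder} along the two paths of links. At $q_1$ do this $\ker\beta$-equivariantly, and transport the result to the other $q_i$ by $K_k$. This gives the required round boundaries.
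\end{proof}

\subsection{The shear}

We recall Cheeger's deformation \cite{Che73}. Let $\xi$ generate an isometric circle action of period $2\pi$ on $(N,g)$. The quotient $(N\times S^1_\delta)/S^1$, where $S^1_\delta$ has radius $\delta$, is $N$ with the metric
$$g^\delta=g-\frac{\xi^\flat\otimes\xi^\flat}{\delta^2+|\xi|^2}.$$
By O'Neill's formula, this preserves $\sec\ge0$, and it preserves $\sec>0$ at any given point. Also $g^\delta\to g$ as $\delta\to\infty$.

\begin{proof}[Proof of Proposition \ref{prop:shear}]
Let $T$ act on $\CP^2=\mathbb P(\C_0\oplus\C_\alpha\oplus\C_\beta)$, with homogeneous coordinates $z_0,z_1,z_2$. The coordinate points $p_0,p_1,p_2$ are fixed, with weights
$$(\alpha,\beta),\qquad(-\alpha,\beta-\alpha),\qquad(-\beta,\alpha-\beta).$$
We split the blow-up of $\CP^2$ at $p_2$ into two caps in two ways, within one class.

\textbf{Step 1: a path of metrics on $\CP^2$.} Let $w$ be a smooth concave function on $[0,\pi/2]$, equal to $\sin t$ near $0$ and constant on $[\pi/8,\pi/2]$. Put $w_s=(1-s)\sin+\,sw$ for $0\le s\le1$. For $i=0,1$, write the points of $S^5$ with $z_i=e^{\mathrm i\vartheta}\cos t$ and with the other two coordinates in $\sin t\cdot S^3$. The metric
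$$dt^2+w_s(\pi/2-t)^2d\vartheta^2+w_s(t)^2g_{S^3}$$
is smooth and invariant under the diagonal torus. It has $\sec\ge0$, because both warping functions are concave, they are monotone in opposite directions, and $|w_s'|\le1$. For $s=0$ it is round. Divide by the Hopf circle and join the two resulting paths. This gives $T$-invariant metrics $g_s$, $s\in[-1,1]$, on $\CP^2$ with $\sec\ge0$. Here $g_0$ is the Fubini--Study metric, and $g_{-1},g_1$ correspond to $w$ with $i=0,1$ respectively.

\textbf{Step 2: blowing up $p_2$.} Let $g_s^\delta$ be the Cheeger deformation along the circle $\ker\alpha$, which acts on $T_{p_2}\CP^2$ by scalars. Choose $T$-equivariant normal coordinates for $g_s$ at $p_2$, depending continuously on $s$, and dilate them by $\delta^{-1}$. As $\delta\to0$, the metrics $\delta^{-2}g_s^\delta$ converge to the Cheeger deformation $g_\infty$ of flat $\C^2$ along the Hopf circle, with parameter $1$. The convergence is smooth on compact sets and uniform in $s$.

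By Lemma \ref{lem:bolt}, $g_\infty$ has $\Ric>0$ away from the origin. Moreover, a ball $\{|x|<R\}$ in it can be replaced by a $U(2)$-invariant metric with $\Ric>0$ on the blow-up of that ball. Make this replacement, and interpolate between $g_\infty$ and $\delta^{-2}g_s^\delta$ on $\{R\le|x|\le2R\}$ with a fixed radial cutoff. For small $\delta$ the interpolated metric has $\Ric>0$ there, for all $s$. Fix such a $\delta$. We get a path of quasi-positive $T$-invariant metrics $G_s$ on the blow-up $\CP^2\#\overline{\CP}{}^2$. Let $\mathcal F$ be their class.

\textbf{Step 3: filling $\mathcal F$.} The metric $G_0$ is $U(2)$-invariant and has the form \eqref{eq:fh}. For $r=|x|\ge2R$ it has $\sec>0$, with
$$f=f_0(\delta^{-1}\sin\delta r\cos\delta r),\qquad h=\delta^{-1}\sin\delta r,$$
where $f_0(r)=r/\sqrt{1+r^2}$. So for small $\delta$ the conditions $\Ric>0$, $f''/f<0$, $f\le1\le h$ and $h'^2<2$ hold in this region. They hold in the inner region by Lemma \ref{lem:bolt}, and in the interpolation region by closeness to $g_\infty$. Lemma \ref{lem:fill} gives $\emptyset\trans\mathcal F$.

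\textbf{Step 4: the two splittings.} For $i=0,1$ consider the corresponding end of the path $G_s$. It is a product near $Z_i=\{t=\pi/4\}$. The metric on $Z_i$ is obtained from a round $S^3$ by two Cheeger deformations, so it has $\sec>0$. The hypersurface $Z_i$ divides the manifold into a disc $D_i$ around $p_i$ and a complement $E_i$ containing the exceptional sphere.

Up to scale, $D_i$ is obtained from $dt^2+w(t)^2g_{S^3}$ by two Cheeger deformations. So it has $\sec>0$ at $p_i$, and both $D_i$ and $E_i$ are caps. On the double $D_i\cup D_i$, undo the two deformations and then deform the concave warping function linearly to that of a round sphere. All these metrics have $\sec\ge0$, with $\sec>0$ at the poles. From the weights at $p_0$ and $p_1$ we get the following equalities of classes:
$$D_0\cup D_0=S(\alpha,\beta),\qquad D_1\cup D_1=S(\alpha,\beta-\alpha),\qquad D_0\cup E_0=\mathcal F=D_1\cup E_1.$$
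(The sign of a weight does not matter, by complex conjugation.) Proposition \ref{prop:caps} for the triples $(D_0,D_0,E_0)$ and $(D_1,E_1,D_1)$ gives
$$S(\alpha,\beta)+\mathcal F\trans\mathcal F,\qquad\mathcal F+\mathcal F\trans S(\alpha,\beta-\alpha).$$
By Step 3, $S(\alpha,\beta)\trans\mathcal F\trans S(\alpha,\beta-\alpha)$.
\end{proof}

\section{Virtual abelianness}

In this section $X$ is the universal cover in Theorem \ref{thm:abelian}, with base point $p$. Its asymptotic cones form a compact family. Each of them is a metric cone $(Y,y)=\R^k\times C(Z)$ with vertex $y$, where $C(Z)$ contains no line \cite{CC96}. We have $\Isom(Y)=\Isom(\R^k)\times\Isom(C(Z))$, and the last factor is a compact Lie group \cite{CC00}.

For an isometry $g$ of a pointed space $(Y,y)$, put
$$|g|_r=r^{-1}\sup\{d(x,gx):d(x,y)\le r\}.$$
This is subadditive and symmetric. For isometries of a cone that fix the vertex, it is independent of $r$ and invariant under conjugation by such isometries. We use the absence of small subgroups in the following form.

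\begin{lem}[{\cite[Theorem 0.8]{PR18}}]\label{lem:nss}
There is $\eps_0=\eps_0(n,\theta)\in(0,1]$ with the following property. Let $Y$ be a rescaling of $X$ or an asymptotic cone of $X$. A subgroup of $\Isom(Y)$ all of whose elements satisfy $|g|_1\le\eps_0$ is trivial.
\end{lem}

Put $\eps=\eps_0/4$.

\begin{lem}\label{lem:powers}
There is an integer $L>8$ such that, for every isometry $g$ of every asymptotic cone of $X$, the bounds $|g^j|_L\le\eps$ for $1\le j\le8L$ imply $|g|_1<\eps$.
\end{lem}

\begin{proof}
Write $g$ as an isometry $U$ fixing the vertex, followed by the translation by $b\in\R^k$. Then $g^j$ is $U^j$ followed by the translation by $b_j=b+Ub+\dots+U^{j-1}b$. For $j\le8L$ we have $|b_j|\le\eps L$, and so $|U^j|_1=|U^j|_L\le2\eps\le1/2$. Therefore
$$\eps L\ge|b_{8L}|\ge4L|b|,$$
that is, $|b|\le\eps/4$. If $|g|_1\ge\eps$, it follows that $|U|_1\ge3\eps/4$.

If this happens for arbitrarily large $L$, pass to a limit. We get an isometry $U\ne\mathrm{id}$ of an asymptotic cone with $|U^j|_1\le2\eps$ for all $j$. This contradicts Lemma \ref{lem:nss}.
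\end{proof}

\begin{lem}\label{lem:exit}
Let $w\in\pi_1(M)$ have infinite order, and put $k(r)=\min\{k\ge1:|w^k|_r>\eps\}$. Then $k(L^i)=o(L^{2i})$ as $i\to\infty$.
\end{lem}

\begin{proof}
The number $k(r)$ is finite, because the orbits of $w$ are unbounded. Since $8L<L^2$, it suffices to show that $k(Lr)\le8L\,k(r)$ for large $r$. Suppose this fails along $r_i\to\infty$. Then $g_i=w^{k(r_i)}$ satisfies $|g_i|_{r_i}>\eps$ and $|g_i^j|_{Lr_i}\le\eps$ for $1\le j\le8L$. A subsequential limit of $(r_i^{-1}X,p,g_i)$ contradicts Lemma \ref{lem:powers}.
\end{proof}

\begin{prop}\label{prop:heis}
Every finitely generated nilpotent subgroup $\Gamma$ of $\pi_1(M)$ has finite commutator subgroup.
\end{prop}

\begin{proof}
Suppose not. A torsion-free nilpotent group that is virtually abelian is abelian. Hence $\Gamma$ has a nonabelian torsion-free subgroup of finite index. Take $a$ in its second center but not in its center, and take $b$ not commuting with $a$. Then $z=[a,b]$ has infinite order and commutes with $a$ and $b$, so $[a^s,b^t]=z^{st}$.

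Choose a subsequence $r_i$ of the powers of $L$ such that $r_i^{-1}X$ converges to a cone $Y$. The group $\Isom(Y)$ embeds in $\Isom(\R^N)$ for some $N$.

We claim that if $c=[g,h]$ commutes with $g$ and $h$ in $\Isom(\R^N)$, then $c^{N!}=\mathrm{id}$. The linear parts of $g$ and $h$ preserve each complex eigenspace of the linear part of $c$. Taking determinants there shows that each eigenvalue is a root of unity of order at most $N$. So $c^{N!}$ is the translation by a vector $\xi$, which is fixed by the linear parts of $g$ and $h$. Thus $g$ and $h$ change the function $\langle\cdot,\xi\rangle$ by constants, and $c$ preserves it. Hence $\xi=0$.

Put $w=z^{N!}$. For any integers $0\le s_i,t_i\le r_i$, the elements $a^{s_i}$ and $b^{t_i}$ move $p$ by $O(r_i)$. So they subconverge to isometries of $Y$ that commute with their commutator. By the claim, $|w^{s_it_i}|_{r_i}\to0$. Every integer $1\le k\le r_i^2$ has the form $s\cdot r_i+t\cdot1$ with $0\le s,t\le r_i$. Therefore $\max_{1\le k\le r_i^2}|w^k|_{r_i}\to0$, and $k(r_i)>r_i^2$ for large $i$. This contradicts Lemma \ref{lem:exit}.
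\end{proof}

\subsection*{Proof of Theorem \ref{thm:abelian}}

We reduce to nilpotent groups as in \cite{Hua26}. It suffices to bound the index uniformly for finitely generated subgroups of $\pi_1(M)$. Indeed, exhaust $\pi_1(M)$ by such subgroups, each acting on $\{1,\dots,C\}$ with the stabilizer of $1$ abelian. A diagonal subsequence of these actions converges to an action of $\pi_1(M)$ with the same property.

By \cite{KW11}, each finitely generated subgroup has a nilpotent subgroup $\Gamma$ of index at most $C(n)$ and step at most $n$. By Proposition \ref{prop:heis}, $[\Gamma,\Gamma]$ is finite. It remains to bound the index of the center of $\Gamma$. Such a bound can be obtained from \cite{Pan24,Pan25}; here is a direct argument.

Along a suitable blow-down, every $\gamma\in\Gamma$ converges to an isometry $\iota(\gamma)$ of a cone $Y$, fixing the vertex. The map $\iota$ is a homomorphism. It is injective on $[\Gamma,\Gamma]$, by Lemma \ref{lem:nss} applied to rescalings of $X$.

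We claim that $a\in\Gamma$ is central if $|\iota(a)|_1\le2^{-n}\eps_0$. Note that $|\iota[a,b]|_1\le2|\iota(a)|_1$ for all $b$. If $a$ is not central, then after at most $n-2$ commutators we reach a noncentral element $a'$ of the second center. The set $\{[a',b]:b\in\Gamma\}$ is a nontrivial subgroup of $[\Gamma,\Gamma]$. Its image under $\iota$ satisfies $|\cdot|_1\le\eps_0$, which contradicts Lemma \ref{lem:nss}.

Finally, cover the closed unit ball of $Y$ by $N=N(n,\theta)$ balls of radius $2^{-n-2}\eps_0$ with centers in it. For each $\gamma$ and each center, record one ball containing the image of that center under $\iota(\gamma)$. If $\gamma$ and $\gamma'$ have the same record, then $|\iota(\gamma^{-1}\gamma')|_1\le2^{-n}\eps_0$. So the center of $\Gamma$ has index at most $N^N$. \qed

\section{Appendix}

Write the unit round metric on $S^3$ as $\sigma^2+\check g$, where $\sigma$ is the Hopf connection form and $\check g$ comes from the $2$-sphere of radius $1/2$. The $U(2)$-invariant metric
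\begin{equation}\label{eq:fh}
dr^2+f(r)^2\sigma^2+h(r)^2\check g
\end{equation}
has diagonal Ricci tensor. Its eigenvalues in the radial, fiber and horizontal directions are
\begin{gather*}
R_1=-\frac{f''}f-\frac{2h''}h,\qquad R_2=-\frac{f''}f-\frac{2f'h'}{fh}+\frac{2f^2}{h^4},\\
h^2R_3=4-h\Bigl(h''+\frac{f'h'}f\Bigr)-h'^2-\frac{2f^2}{h^2}.
\end{gather*}

\subsection{A metric on the blow-up of $\C^2$}

The metric $g_\infty$ is \eqref{eq:fh} with $f=f_0(r)=r/\sqrt{1+r^2}$ and $h=r$. The following replacement is in the spirit of the surgery of Sha and Yang \cite{SY91} and of the Taub-bolt metric \cite{Pag78}.

\begin{lem}\label{lem:bolt}
The metric $g_\infty$ has $\Ric>0$ on $\C^2\setminus\{0\}$. The blow-up of $\C^2$ at the origin has a metric \eqref{eq:fh} with
$$\Ric>0,\qquad f''/f<0,\qquad f\le1\le h,\qquad|h'|\le1,$$
which coincides with $g_\infty$ on $\{h\ge R\}$ for some $R>1$.
\end{lem}

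\begin{proof}
Use $h$ as the coordinate, and consider
$$\frac{dh^2}{P(h)}+P(h)f_0(h)^2\sigma^2+h^2\check g .$$
With dots denoting $d/dh$, substitution gives
$$R_1=R_2=-\frac{\ddot P}2-\frac{\dot P}h\Bigl(1+\frac3{2(1+h^2)}\Bigr)+\frac{3P}{(1+h^2)^2},\qquad h^2R_3=4-E,$$
where $E=h\dot P+P+3P/(1+h^2)$. One also checks that $\dot E=-2hR_1$. The choice $P\equiv1$ gives $g_\infty$, and proves the first assertion.

Since $\int_1^\infty(1+h^2)^{3/2}h^{-5}dh>1$, there is a smooth nonincreasing compactly supported function $q$ on $[1,\infty)$, with $q(1)=1$ and $\dot q(1)<0$, such that
$$P(h)=\int_1^hq(x)\frac{(1+x^2)^{3/2}}{x^5}\,dx$$
equals $1$ for large $h$. We have $P(1)=0$ and $\frac12\dot P(1)f_0(1)=1$. So at $h=1$ the function $h$ is even in $r$, and $f$ is odd with $f'=1$. The metric therefore closes up smoothly along the exceptional sphere. Moreover,
$$R_1=-\frac{\dot q\,(1+h^2)^{3/2}}{2h^5}+\frac{3P}{(1+h^2)^2}>0 .$$
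Hence $E\le E(1)=2\sqrt2<4$, and $R_3>0$. Finally $-f''/f=R_1+\dot P/h>0$ and $h'^2=P\le1$.
\end{proof}

\subsection{Filling $\CP^2\#\overline{\CP}{}^2$}

\begin{lem}\label{lem:fill}
Let \eqref{eq:fh}, $0\le r\le\ell$, define a smooth metric on $\CP^2\#\overline{\CP}{}^2$, with $f$ vanishing at both ends. Suppose that $\Ric>0$, $f''/f<0$, $f\le1\le h$ and $h'^2<2$. Then its class $\mathcal F$ satisfies $\emptyset\trans\mathcal F$, equivariantly under $U(2)$.
\end{lem}

\begin{proof}
Replace $h$ by $h_\mu=\mu h+1-\mu$, $0\le\mu\le1$, and put $\lambda=\mu h/h_\mu\in[0,1]$. Since $1\le h_\mu\le h$, the new eigenvalues satisfy
$$R_i^\mu\ge\lambda R_i+(1-\lambda)(-f''/f)>0,\qquad i=1,2.$$
Let $D=\max\{0,h''+f'h'/f\}$. The function $x^{-2}$ is convex, so
$$4-h_\mu^2R_3^\mu\le\mu\Bigl(hD+h'^2+\frac{2f^2}{h^2}\Bigr)+2(1-\mu)f^2<4 .$$
Indeed, the bracket is less than $4$: if $D>0$ this is the inequality $R_3>0$, and if $D=0$ it follows from the bounds on $f,h,h'$. So we may assume $h\equiv1$.

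For $h\equiv1$, the conditions $f''/f<0$ and $f\le1$ imply $\Ric>0$. They are preserved by replacing $f(r)$ with $cf(r/c)$ for $0<c\le1$, and by linear interpolation between functions on the same interval. Hence $\mathcal F$ contains the metric with $h\equiv1$, $\ell=\pi/2$ and $f=f_0(\frac12\sin2r)$.

This metric is the boundary of $(S^3\times S^3_+)/S^1$. Here $S^3_+$ is a hemisphere of radius $1/2$, and the circle acts by the Hopf action on the first factor and by a rotation fixing the pole on the second. The group $U(2)$ acts through the first factor. The horizontal space has codimension one in the product, so it meets each factor in dimension at least two. O'Neill's formula then gives $\Ric>0$. The boundary is totally geodesic, and a small invariant conformal change makes it strictly convex without changing the induced metric. It is then outgoing at all sufficiently small levels.
\end{proof}

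\end{document}
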